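\documentclass[preprint,12pt]{elsarticle}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue, urlcolor=blue]{hyperref}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[theo]{Remark}
\newtheorem{ex}[theo]{Example}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\A}{\mathcal{A}}
\newcommand{\wA}{\widetilde{\mathcal{A}}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Cr}{C_r^*(\Gamma)}

\journal{}

\begin{document}

\begin{frontmatter}

\title{Maximality and rigidity related to \\ boundary crossed products of lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
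Let $\Gamma$ be an irreducible lattice in a centre-free semisimple group $G$, with Furstenberg boundary $G/P$. We show that if $G$ has rank at least two, then every $C^*$-algebra between $C_r^*(\Gamma)$ and $C(G/P)\rtimes_r\Gamma$ contains the Fourier coefficients of its elements, and these coefficients form $C(G/Q)$ for a parabolic subgroup $Q$. This noncommutative form of Dani's factor theorem was known for products of rank-one groups. We deduce that the maximal $C^*$-subalgebras containing $C_r^*(\Gamma)$ correspond to the simple roots, and that no proper intermediate algebra is nuclear. All three statements fail for every lattice in a simple Lie group of rank one. Whether $Q$ always determines the intermediate algebra is a separate approximation problem. It contains Roe's invariant translation approximation problem for $\Gamma$, and we solve it only when $Q$ has the approximation property.
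\end{abstract}

\end{frontmatter}

\section{Introduction}

Many rigidity theorems can be read as descriptions of the algebras lying between two given operator algebras. Let $\Gamma$ be an irreducible lattice in a semisimple group $G$ of rank at least two, and let $X=G/P$, where $P$ is a minimal parabolic subgroup. The factor theorem of Margulis \cite{Mar91} says that each measurable $\Gamma$-quotient of $X$ is $G/Q$ for a parabolic subgroup $Q$. Dani \cite{Dani84} proved the same for continuous quotients. The measurable theorem has a noncommutative version, due to Boutonnet and Houdayer \cite{BH23}: each von Neumann algebra between $L(\Gamma)$ and $L^\infty(X)\rtimes\Gamma$ equals some $L^\infty(G/Q)\rtimes\Gamma$. In particular, this inclusion remembers the rank of $G$, as Connes' rigidity conjecture predicts for $L(\Gamma)$ alone.

The corresponding problem for Dani's theorem concerns the inclusion
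\[
\Cr\subset \A\coloneqq C(X)\rtimes_r\Gamma .
\]
Call a $C^*$-algebra between these two \emph{intermediate}, and let $E:\A\to C(X)$ be the canonical expectation. The problem has two parts. The rigidity part asks whether every intermediate $\D$ satisfies $E(\D)\subset\D$, that is, whether the action is \emph{almost reflecting} in the sense of Amrutam, Glasner and Glasner \cite{AGG24}. The approximation part asks whether an element with Fourier coefficients in $C(G/Q)$ must lie in $C(G/Q)\rtimes_r\Gamma$.

The results of \cite{AGG24} establish the first property for uniformly rigid actions, a class which excludes boundaries. Houdayer and Le Bars \cite{HLB26} recently classified the intermediate algebras when $G$ is a product of rank-one groups. To our knowledge, the rigidity part has remained open whenever $G$ has a simple factor of higher rank, for instance for $\mathrm{SL}_3(\mathbb Z)$. We settle it for all irreducible higher-rank lattices, over arbitrary local fields.

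Let $\Delta$ be the set of simple roots. For $\theta\subset\Delta$, write $P_\theta$ for the standard parabolic subgroup and put $X_\theta=G/P_\theta$. Let $\A_\theta=C(X_\theta)\rtimes_r\Gamma$, and let $\wA_\theta$ consist of the elements of $\A$ whose Fourier coefficients all lie in $C(X_\theta)$.

\begin{theo}[Theorem \ref{thm:invariant} and Corollary \ref{cor:factor}]\label{T:A}
Suppose that $G$ has rank at least two. For every intermediate $C^*$-algebra $\D$ there is a unique $\theta\subset\Delta$ such that
\[
E(\D)=\D\cap C(X)=C(X_\theta)\qquad\text{and}\qquad \A_\theta\subset\D\subset\wA_\theta .
\]
The first two equalities hold, more generally, for every unital $C^*$-subalgebra of $\A$ normalized by $\Gamma$.
\end{theo}

For $\D\subset C(X)$ the last statement is Dani's theorem, which we do not use.

We do not settle the approximation part in full. The equality $\A_\Delta=\wA_\Delta$ is equivalent to Roe's invariant translation approximation property for $\Gamma$ \cite{Roe03}. That property follows from the approximation property (AP) \cite{Zac06}, but $\mathrm{SL}_3(\mathbb Z)$ lacks AP \cite{LdlS11}, and we leave Roe's problem for it open. We do prove $\A_\theta=\wA_\theta$ whenever the roots in $\theta$ are pairwise orthogonal. This recovers the classification of \cite{HLB26} for products of rank-one algebraic groups, and it is enough for the following unconditional results.

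\begin{theo}[Theorem \ref{thm:maximal} and Corollary \ref{cor:ranktwo}]\label{T:B}
Suppose that $G$ has rank at least two.
\begin{enumerate}
\item The maximal $C^*$-subalgebras of $\A$ containing $\Cr$ are exactly the algebras $\A_{\{\alpha\}}$, $\alpha\in\Delta$. Their number is the rank of $G$.
\item $\A$ is the only nuclear intermediate $C^*$-algebra.
\item If the rank is two, then $\A$ and these two subalgebras are the only intermediate $C^*$-algebras not contained in $\wA_\Delta\cong C_u^*(\Gamma)\cap L(\Gamma)$.
\end{enumerate}
\end{theo}

Thus $\A$ is a minimal ambient nuclear $C^*$-algebra of $\Cr$. The first such inclusions were constructed by Suzuki \cite{Suz17b}, from generic Cantor actions of groups with AP.

The rank assumption cannot be removed. In rank one there can be quotients of $X$ that are not flag manifolds \cite{Spa81}. We find intermediate algebras that do not come from any quotient of $X$.

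\begin{theo}[Theorem \ref{thm:rankone}]\label{T:C}
Let $\Gamma$ be a lattice in a connected centre-free simple Lie group of real rank one. Then $\A$ has a continuum of maximal $C^*$-subalgebras $\D\supset\Cr$ which are simple and nuclear and satisfy $\D\cap C(X)=\mathbb C1\neq E(\D)$.
\end{theo}

Our plan comes from the proof by Oyetunbi and Yang \cite{OY25} that $\mathcal O_2$ is maximal in the $2$-adic ring $C^*$-algebra $\mathcal Q_2$. They first use Rokhlin towers lying in the smaller algebra, through \cite{AHS23}, to remove the nontrivial Fourier modes. They then show, in the coefficient algebra, that one extra point forces a whole generator. Here the smaller algebra contains no nonconstant function on $X$ from which to build towers. We use its unitaries instead to move a set of almost full measure onto the base of a tower, while keeping one root direction uncontracted. The cut-off functions then disappear in the limit, and a function varying in that direction is left in $\D$.

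The contraction along a wall of the Weyl chamber is borrowed from Margulis and Dani. Averaging over conjugates goes back to Powers \cite{Pow75}, and was applied to intermediate algebras in \cite{AK20,AGG24}. Theorem \ref{T:C} is modelled on the inclusion in \cite{OY25} itself, where the two algebras differ along a single orbit. Our $\D$ differs from $\A$ at a single pair of irreducible representations.

\section{Preliminaries and notations}

This section fixes the groups under consideration and collects the facts about boundaries, crossed products and multipliers that the proofs require.

\subsection{Some basics on semisimple groups}\label{SS:groups}

Throughout, $G=G_1\times\dots\times G_l$. Each $G_i$ is the quotient of $\mathbf G_i(k_i)$ by its centre, where $k_i$ is a local field and $\mathbf G_i$ is a simply connected, absolutely almost simple, isotropic $k_i$-group. The $G_i$ are simple and nondiscrete, and $G$ is unimodular. This class contains every connected semisimple Lie group with trivial centre and no compact factors. We fix a lattice $\Gamma\subset G$ which is \emph{irreducible}, meaning that its projection to each proper subproduct is dense.

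Fix a minimal parabolic subgroup $P$, with set of simple roots $\Delta$. The \emph{rank} of $G$ is $|\Delta|$. In subscripts we write $\alpha$ for $\{\alpha\}$. We use the following standard facts; see \cite[Chapters I and II]{Mar91}.

\begin{itemize}
\item[(G1)] The subgroups of $G$ containing $P$ are the closed groups $P_\theta$, $\theta\subset\Delta$. The map $\theta\mapsto P_\theta$ is an order isomorphism, with $P_\emptyset=P$ and $P_\Delta=G$. The group $P_\theta$ is amenable exactly when $\theta=\emptyset$. The space $X=G/P$ is compact and metrizable.

\item[(G2)] Let $\alpha\in\Delta$. Then $P_\alpha=L_\alpha P$, where $L_\alpha$ is the standard Levi subgroup. Let $V_\alpha$ be the unipotent radical of the opposite parabolic subgroup, and put $S_\alpha=P_\alpha/P$. The map $(v,z)\mapsto vz$ is a homeomorphism of $V_\alpha\times S_\alpha$ onto an open set $\Omega_\alpha\subset X$. For each $x\in X$, the set $\{h\in G:hx\notin\Omega_\alpha\}$ is Haar null.

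\item[(G3)] Let $|\Delta|\ge2$. Choose $s_\alpha\in P$ in the maximal split torus with $\alpha(s_\alpha)=1$ and $|\beta(s_\alpha)|>1$ for all $\beta\in\Delta\setminus\{\alpha\}$. Then $s_\alpha$ centralizes $L_\alpha$, and $s_\alpha^kvs_\alpha^{-k}\to e$ as $k\to\infty$, uniformly for $v$ in compact subsets of $V_\alpha$. Moreover, $s_\alpha$ acts ergodically on $G/\Gamma$ (Moore's ergodicity theorem).
\end{itemize}

We regard $C(X_\theta)$ as a subalgebra of $C(X)$. Thus $C(X_\alpha)$ consists of the functions that are constant on each set $gS_\alpha$, $g\in G$. By (G1),
\begin{equation}\label{eqn:intersection}
C(X_\theta)=\{f\in C(X): f\in C(X_\alpha)\text{ for all }\alpha\in\theta\}.
\end{equation}
Define $p_\alpha:\Omega_\alpha\to S_\alpha$ by $p_\alpha(vz)=z$. The element $s_\alpha$ fixes $S_\alpha=L_\alpha P/P$ pointwise, so $s_\alpha^kvz=(s_\alpha^kvs_\alpha^{-k})z$. Hence
\begin{equation}\label{eqn:contraction}
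s_\alpha^kx\longrightarrow p_\alpha(x)\quad\text{uniformly on compact subsets of }\Omega_\alpha .
\end{equation}

\begin{lem}\label{lem:free}
For each $\alpha\in\Delta$, the set $R_\alpha$ of all $g\in G$ such that $gP_\alpha\in X_\alpha$ has trivial stabilizer in $\Gamma$ is dense in $G$.
\end{lem}

\begin{proof}
Let $\alpha$ be a root of $G_i$, and let $N$ be the product of the other factors. The discrete group $\Gamma\cap N$ is normalized by the dense projection of $\Gamma$ to $N$. It is therefore normal in $N$, and so trivial. Since $G_i$ is simple, it follows that $\Gamma$ acts faithfully on $X_\alpha$.

The space $X_\alpha$ is the set of $k_i$-points of a smooth irreducible variety. The fixed points of any $t\in\Gamma\setminus\{e\}$ form a proper Zariski closed subset, which is nowhere dense. Now apply Baire's theorem and the openness of $G\to X_\alpha$.
\end{proof}

\subsection{Fourier coefficients}

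We write $\lambda_\gamma$ for the canonical unitaries in $\A$, so that $\lambda_\gamma^*f\lambda_\gamma=f\circ\gamma$ for $f\in C(X)$. The \emph{Fourier coefficients} of $a\in\A$ are $a_\gamma=E(a\lambda_\gamma^*)$. Each $x\in X$ gives a regular representation $\pi_x$ of $\A$ on $\ell^2(\Gamma)$, and
\begin{equation}\label{eqn:regular}
\langle\pi_x(a)\delta_{r'},\delta_r\rangle=a_{rr'^{-1}}(rx),\qquad \|a\|=\sup_{x\in X}\|\pi_x(a)\|.
\end{equation}
So $a\in\wA_\theta$ exactly when $\pi_x(a)$ depends only on the image of $x$ in $X_\theta$. In particular, $\wA_\theta$ is a $C^*$-algebra containing $\A_\theta$. Note that $\A_\emptyset=\A$ and $\A_\Delta=\Cr$.

Since $P$ is amenable, so is the action of $\Gamma$ on $X$. Hence $\A$ is nuclear and coincides with the full crossed product \cite[Sections 4.3 and 5.4]{BO08}.

\begin{defn}[\cite{Roe03}]
Let $C_u^*(\Gamma)\subset B(\ell^2(\Gamma))$ be the $C^*$-algebra generated by $\ell^\infty(\Gamma)$ and the left translations. The group $\Gamma$ has the \emph{invariant translation approximation property} (ITAP) if $C_u^*(\Gamma)\cap L(\Gamma)=\Cr$.
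\end{defn}

\subsection{The approximation property}\label{SS:AP}

Let $Q$ be a locally compact group. A continuous function $\varphi$ on $Q$ is a \emph{Herz--Schur multiplier} if $\varphi(qq'^{-1})=\langle\xi(q),\eta(q')\rangle$ for bounded maps $\xi,\eta$ from $Q$ to a Hilbert space. These functions form a Banach space $M_0A(Q)$, whose norm $\|\varphi\|_{cb}$ is the infimum of $\|\xi\|_\infty\|\eta\|_\infty$. Its predual $M_0A(Q)_*$ is the norm closure of $L^1(Q)$ in $M_0A(Q)^*$.

\begin{defn}[\cite{HK94}]
The group $Q$ has \emph{AP} if some net of compactly supported functions in its Fourier algebra converges weak$^*$ to $1$ in $M_0A(Q)$.
\end{defn}

Amenable groups and weakly amenable groups have AP, and AP is preserved under extensions \cite{HK94}. Simple groups of rank one over local fields are weakly amenable \cite{CH89,Szw91}. The noncompact simple factors of the Levi subgroup of $P_\theta$ correspond to the connected components of $\theta$ in the Dynkin diagram. Hence $P_\theta$ has AP whenever the roots in $\theta$ are pairwise orthogonal.

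\section{A factor theorem for $C(G/P)\rtimes_r\Gamma$}\label{sec:factor}

This section proves Theorem \ref{T:A}, and we assume throughout it that $|\Delta|\ge2$. Until the end of Proposition \ref{prop:averaging}, fix $\alpha\in\Delta$ and $g\in R_\alpha$. For $f\in C(X)$, define a bounded Borel function $f_g$ on $X$ by
\[
f_g(x)=\begin{cases} f(g\,p_\alpha(x)) & \text{if }x\in\Omega_\alpha,\\ 0&\text{otherwise.}\end{cases}
\]
It is continuous on $\Omega_\alpha$, and $f_g(z)=f(gz)$ for $z\in S_\alpha$.

We begin with the towers.

\begin{lem}\label{lem:towers}
For each $h\in G$ there is a sequence $(\gamma_n)$ in $\Gamma$ such that the following hold for every compact set $K\subset h^{-1}\Omega_\alpha$.
\begin{enumerate}
\item $\gamma_nx\to g\,p_\alpha(hx)$ uniformly for $x\in K$.
\item For each $t\in\Gamma\setminus\{e\}$, we have $t\gamma_nK\cap\gamma_nK=\emptyset$ for all large $n$.
\end{enumerate}
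\end{lem}

\begin{proof}
Let $U$ and $W$ be open neighbourhoods of $g$ and $h$. The images of $W$ and $U^{-1}$ in $G/\Gamma$ have positive measure. By (G3) and the mean ergodic theorem, $s_\alpha^kW\Gamma$ meets $U^{-1}\Gamma$ for infinitely many $k\ge0$. For such $k$, the set $Us_\alpha^kW$ meets $\Gamma$. Shrinking $U$ and $W$, we obtain
\[
\gamma_n=g_ns_\alpha^{k_n}h_n\in\Gamma\quad\text{with}\quad g_n\to g,\quad h_n\to h,\quad k_n\to\infty .
\]
For large $n$ the sets $h_nK$ lie in one compact subset of $\Omega_\alpha$, so (i) follows from \eqref{eqn:contraction}.

Let $t\neq e$. Since $g\in R_\alpha$, the compact sets $gS_\alpha$ and $tgS_\alpha$ are disjoint. Choose an open set $O\supset gS_\alpha$ with $tO\cap O=\emptyset$. By (i), $\gamma_nK\subset O$ for large $n$, which gives (ii).
\end{proof}

Cutting down to the base of a tower removes all nontrivial Fourier modes.

\begin{lem}\label{lem:cutdown}
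Let $h$ and $(\gamma_n)$ be as in Lemma \ref{lem:towers}, and let $\chi\in C_c(h^{-1}\Omega_\alpha)$ with $0\le\chi\le1$. Then for every $a\in\A$, with $f=E(a)$,
\[
\chi\,\lambda_{\gamma_n}^*a\lambda_{\gamma_n}\,\chi\longrightarrow\chi^2\cdot(f_g\circ h)\quad\text{in norm.}
\]
\end{lem}

\begin{proof}
Both sides are linear and contractive in $a$, so we may assume that $a=b\lambda_t$ with $b\in C(X)$. If $t=e$, the left side is $\chi^2\cdot(b\circ\gamma_n)$, and Lemma \ref{lem:towers}(i) applies.

If $t\ne e$, the right side is zero. The function $\chi_n=\chi\circ\gamma_n^{-1}$ is supported in $\gamma_n\operatorname{supp}\chi$, and the left side equals
\[
\lambda_{\gamma_n}^*\,\chi_n\,b\,(\chi_n\circ t^{-1})\,\lambda_t\lambda_{\gamma_n}.
\]
This vanishes for large $n$ by Lemma \ref{lem:towers}(ii).
\end{proof}

The function $\chi$ need not belong to the algebra under study, and $f_g\circ h$ need not be continuous. Integrating over $h$ overcomes both difficulties.

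\begin{prop}\label{prop:averaging}
Let $\D\subset\A$ be a closed linear subspace with $\lambda_\gamma^*\D\lambda_\gamma\subset\D$ for all $\gamma\in\Gamma$. Let $a\in\D$, $f=E(a)$ and $u\in C_c(G)$. Then the function
\[
F_u(x)=\int_G u(h)f_g(hx)\,dh
\]
is continuous, and $F_u\circ k\in\D$ for every $k\in G$.
\end{prop}

\begin{proof}
Put $u_k(h)=u(hk^{-1})$. By unimodularity, $F_u\circ k=F_{u_k}$. The map $k\mapsto u_k$ is continuous into $L^1(G)$, so $F_u(kP)=F_{u_k}(P)$ is continuous in $k$. Thus $F_u\in C(X)$. Since $u$ is arbitrary, it remains to show that $F_u\in\D$.

Let $\omega\in\A^*$ vanish on $\D$. Write $\omega=\langle\pi(\cdot)\xi,\eta\rangle$ for a unital representation $\pi$. Let $\mu$ be the complex measure on $X$ representing $\omega|_{C(X)}$, and let $\nu$ be the sum of the spectral measures of $\xi$ and $\eta$ for $\pi|_{C(X)}$. Then $|\mu|\le\nu$. By (G2) and Fubini's theorem,
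\[
\nu(X\setminus h^{-1}\Omega_\alpha)=0\quad\text{for almost every }h\in G .
\]

Fix such an $h$, and take $(\gamma_n)$ from Lemma \ref{lem:towers}. Choose nonnegative functions $\chi_j\in C_c(h^{-1}\Omega_\alpha)$ increasing to the indicator of $h^{-1}\Omega_\alpha$. Then
\[
\varepsilon_j\coloneqq\|\xi-\pi(\chi_j)\xi\|\,\|\eta\|+\|\xi\|\,\|\eta-\pi(\chi_j)\eta\|\longrightarrow0 .
\]
The elements $b_n=\lambda_{\gamma_n}^*a\lambda_{\gamma_n}$ lie in $\D$, so
\[
|\omega(\chi_jb_n\chi_j)|=|\omega(\chi_jb_n\chi_j)-\omega(b_n)|\le\varepsilon_j\|a\|
\]
for all $n$ and $j$. Letting $n\to\infty$ and using Lemma \ref{lem:cutdown}, we get
\[
\Big|\int_X\chi_j(x)^2f_g(hx)\,d\mu(x)\Big|\le\varepsilon_j\|a\|.
\]
Letting $j\to\infty$ gives $\int_Xf_g(hx)\,d\mu(x)=0$.

This holds for almost every $h$. Multiplying by $u(h)$ and integrating, we obtain $\omega(F_u)=0$. By the Hahn--Banach theorem, $F_u\in\D$.
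\end{proof}

We come to the main result of the section.

\begin{theo}\label{thm:invariant}
Let $\D\subset\A$ be a $C^*$-subalgebra containing $1$ with $\lambda_\gamma^*\D\lambda_\gamma\subset\D$ for all $\gamma\in\Gamma$. Then there is a unique $\theta\subset\Delta$ such that
\[
E(\D)=\D\cap C(X)=C(X_\theta).
\]
\end{theo}

\begin{proof}
Put
\[
\D_G=\{F\in C(X):F\circ k\in\D\text{ for all }k\in G\}.
\]
This is a $G$-invariant unital $C^*$-subalgebra of $C(X)$. Its spectrum is a $G$-equivariant quotient of $G/P$, so $\D_G=C(X_\theta)$ for some $\theta$ by (G1). Clearly
\[
C(X_\theta)\subset\D\cap C(X)\subset E(\D).
\]

Suppose that some $f\in E(\D)$ is not in $C(X_\theta)$. By \eqref{eqn:intersection}, there are $\alpha\in\theta$, $g\in G$ and $z,z'\in S_\alpha$ with $f(gz)\neq f(gz')$. This condition is open in $g$, so by Lemma \ref{lem:free} we may take $g\in R_\alpha$. Proposition \ref{prop:averaging} gives
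\[
F_u\in\D_G\subset C(X_\alpha)\quad\text{for all }u\in C_c(G),
\]
and hence $F_u(z)=F_u(z')$. Now let $u$ run through probability densities whose supports shrink to $e$. Since $f_g$ is continuous at $z$ and $z'$, we have $F_u(z)\to f(gz)$ and $F_u(z')\to f(gz')$. This is a contradiction.

So $E(\D)=C(X_\theta)$. Uniqueness of $\theta$ follows from (G1).
\end{proof}

\begin{cor}\label{cor:factor}
For every intermediate $C^*$-algebra $\D$ there is a unique $\theta\subset\Delta$ with $\A_\theta\subset\D\subset\wA_\theta$.
\end{cor}

\begin{proof}
Take $\theta$ from Theorem \ref{thm:invariant}. Then $\D$ contains $C(X_\theta)$ and every $\lambda_\gamma$, so it contains $\A_\theta$. For $a\in\D$ we have $a_\gamma=E(a\lambda_\gamma^*)\in E(\D)=C(X_\theta)$. Conversely, the two inclusions force $E(\D)=C(X_\theta)$, which determines $\theta$.
\end{proof}

We call this $\theta$ the \emph{type} of $\D$.

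\begin{ex}
Let $\Gamma=\mathrm{PSL}_n(\mathbb Z)$ with $n\ge3$, and let $a\in C(\mathbb{RP}^{n-1})\rtimes_r\Gamma$ have at least one nonconstant Fourier coefficient. Then $a$ and $\Cr$ generate $C(\mathbb{RP}^{n-1})\rtimes_r\Gamma$. Indeed, $\mathbb{RP}^{n-1}=X_\theta$ for a maximal proper subset $\theta$ of $\Delta$. The type of the generated algebra contains $\theta$ and is not $\Delta$, so it equals $\theta$.
\end{ex}

\section{Maximal subalgebras and the rank of $G$}\label{sec:maximal}

To pass from types to maximality, we have to compare $\A_\theta$ with $\wA_\theta$. We do this first, in any rank. We then treat higher rank and rank one in turn.

\subsection{The algebras $\A_\theta$ and $\wA_\theta$}

Even when $\Gamma$ lacks AP, one can use multipliers of $P_\theta$. We transfer them along a cocycle, adapting the induction technique of \cite{HK94}.

Fix $\theta\subset\Delta$ and put $Q=P_\theta$. The map $G\to X_\theta$ has continuous local sections. Choose a finite continuous partition of unity $(\psi_i)$ on $X_\theta$ and continuous sections $\tau_i:\operatorname{supp}\psi_i\to G$. For $\varphi\in M_0A(Q)$ and $\gamma\in\Gamma$, define $\varphi^\gamma\in C(X_\theta)$ by
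\begin{equation}\label{eqn:transfer}
\varphi^\gamma(y)=\sum_{i,j}\psi_i(y)\,\psi_j(\gamma^{-1}y)\,\varphi\big(\tau_i(y)^{-1}\gamma\,\tau_j(\gamma^{-1}y)\big),
\end{equation}
where terms with a vanishing factor $\psi_i$ or $\psi_j$ are omitted. For fixed $\gamma$, the arguments of $\varphi$ range over a compact subset of $Q$. If $\varphi$ has compact support, then $\varphi^\gamma=0$ for all but finitely many $\gamma$, because $\Gamma$ is discrete.

\begin{lem}\label{lem:transfer}
There is a linear map $M_\varphi:\A\to\A$ with $\|M_\varphi\|\le\|\varphi\|_{cb}$ and $(M_\varphi a)_\gamma=\varphi^\gamma a_\gamma$ for all $a$ and $\gamma$. Moreover, $M_1=\operatorname{id}$.
\end{lem}

\begin{proof}
Write $\varphi(qq'^{-1})=\langle\xi(q),\eta(q')\rangle$. Fix $y=gQ\in X_\theta$. For $r\in\Gamma$ with $\psi_i(ry)\ne0$, put $c_i(r)=\tau_i(ry)^{-1}rg\in Q$. Then
\begin{equation}\label{eqn:kernel}
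\varphi^{rr'^{-1}}(ry)=\Big\langle\sum_i\psi_i(ry)\,\xi(c_i(r)),\ \sum_j\psi_j(r'y)\,\eta(c_j(r'))\Big\rangle .
\end{equation}
Both sums are convex combinations. So, as a kernel in $(r,r')$, this is a Schur multiplier on $B(\ell^2(\Gamma))$ of norm at most $\|\varphi\|_{cb}$. By \eqref{eqn:regular}, the map $\sum a_\gamma\lambda_\gamma\mapsto\sum\varphi^\gamma a_\gamma\lambda_\gamma$ on finite sums has norm at most $\|\varphi\|_{cb}$, and it extends by continuity. The last claim is clear from \eqref{eqn:transfer}.
\end{proof}

\begin{prop}\label{prop:AP}
If $P_\theta$ has AP, then $\A_\theta=\wA_\theta$. In particular, this holds when the roots in $\theta$ are pairwise orthogonal.
\end{prop}

\begin{proof}
Fix a probability density $u\in C_c(Q)$. Then $u*1=1$ and $\|u*\varphi\|_{cb}\le\|\varphi\|_{cb}$. For $a\in\A$ and $\omega\in\A^*$, define a functional on $M_0A(Q)$ by
\[
\ell_{a,\omega}(\varphi)=\omega(M_{u*\varphi}a).
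\]
Its norm is at most $\|a\|\,\|\omega\|$.

Suppose that $a=b\lambda_\gamma$ with $b\in C(X)$. The functional $f\mapsto\omega(fb\lambda_\gamma)$ on $C(X_\theta)$ is given by a measure. By \eqref{eqn:transfer}, $\ell_{a,\omega}(\varphi)$ is therefore the integral of $u*\varphi$ against a compactly supported measure on $Q$. By Fubini's theorem, it is the integral of $\varphi$ against a function in $L^1(Q)$. Linearity and the norm bound now give $\ell_{a,\omega}\in M_0A(Q)_*$ for every $a\in\A$.

Let $(\varphi_k)$ be a net witnessing AP. Then $M_{u*\varphi_k}a\to a$ weakly for every $a\in\A$. If $a\in\wA_\theta$, each $M_{u*\varphi_k}a$ has finitely many nonzero coefficients, all in $C(X_\theta)$, so it lies in $\A_\theta$. Since $\A_\theta$ is weakly closed, $a\in\A_\theta$. The last claim follows from Subsection \ref{SS:AP}.
\end{proof}

The next lemma identifies the obstruction at $\theta=\Delta$. It is a routine consequence of amenability of the action, and we claim no novelty for it; compare \cite{Suz17a}.

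\begin{lem}\label{lem:roe}
Each $\pi_x$ restricts to an isomorphism of $\wA_\Delta$ onto $C_u^*(\Gamma)\cap L(\Gamma)$. Hence $\A_\Delta=\wA_\Delta$ if and only if $\Gamma$ has ITAP.
\end{lem}

\begin{proof}
Let $a\in\wA_\Delta$. By \eqref{eqn:regular}, the operator $\pi_x(a)\in C_u^*(\Gamma)$ is independent of $x$, has norm $\|a\|$, and commutes with the right translations. So only surjectivity needs proof.

Take $\theta=\emptyset$ in \eqref{eqn:transfer}. As $P$ is amenable, there are positive definite functions $\varphi_n\in C_c(P)$ with $\varphi_n(e)=1$ and $\varphi_n\to1$ locally uniformly. Then $\varphi_n^\gamma\to1$ uniformly on $X$ for each $\gamma$. Let $m_{n,x}$ be the contractive Schur multiplier given by \eqref{eqn:kernel} for $\varphi_n$ at $x\in X$. We have
\[
\sup_{x\in X}\|m_{n,x}(z)-z\|\longrightarrow0
\]
for $z\in\ell^\infty(\Gamma)\lambda_\gamma$, and hence for all $z\in C_u^*(\Gamma)$.

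Suppose that $z$ also lies in $L(\Gamma)$, with scalar coefficients $z_\gamma$. The finite sums $a_n=\sum_\gamma z_\gamma\varphi_n^\gamma\lambda_\gamma$ satisfy $\pi_x(a_n)=m_{n,x}(z)$. So they converge to some $a\in\A$ with $\pi_x(a)=z$ for all $x$. This $a$ lies in $\wA_\Delta$.
\end{proof}

\begin{lem}\label{lem:nonnuclear}
If $\theta\neq\emptyset$, then no $C^*$-algebra $\D$ with $\A_\theta\subset\D\subset\wA_\theta$ is nuclear.
\end{lem}

\begin{proof}
Give $X_\theta$ a $G$-quasi-invariant probability measure. On $\wA_\theta$ the regular representations are indexed by $y\in X_\theta$. Their direct integral $\pi$ acts on $L^2(X_\theta)\otimes\ell^2(\Gamma)$, and $\pi(\A_\theta)''=L^\infty(X_\theta)\rtimes\Gamma$.

The commutant of this crossed product is generated by $L^\infty(X_\theta)\otimes1$ and the unitaries $\kappa_\gamma\otimes\rho_\gamma$, where $\kappa$ is the Koopman representation and $\rho$ is the right regular representation. By \eqref{eqn:regular}, $\rho_\gamma\pi_y(a)\rho_\gamma^*=\pi_{\gamma y}(a)$. So $\pi(\wA_\theta)$ commutes with these generators, and $\pi(\D)''=L^\infty(X_\theta)\rtimes\Gamma$.

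If $\D$ is nuclear, this von Neumann algebra is injective. The measured action of $\Gamma$ on $G/P_\theta$ is then amenable \cite{AD79}. As $\Gamma$ is a lattice, $P_\theta$ is amenable \cite[Section 4.3]{Zim84}. By (G1), $\theta=\emptyset$.
\end{proof}

\subsection{Maximal $C^*$-subalgebras in higher rank}

\begin{theo}\label{thm:maximal}
Suppose that $|\Delta|\ge2$. The algebras $\A_\alpha$, $\alpha\in\Delta$, are distinct maximal $C^*$-subalgebras of $\A$. Every proper intermediate $C^*$-algebra is contained in one of them and is not nuclear.
\end{theo}

\begin{proof}
The algebra $\A_\alpha$ has type $\{\alpha\}$, and $\A$ has type $\emptyset$. So the $\A_\alpha$ are distinct and proper. By Proposition \ref{prop:AP}, $\A_\alpha=\wA_\alpha$.

Let $\D\ne\A$ be intermediate, of type $\theta$. Since $\A_\theta\subset\D$, we have $\theta\ne\emptyset$. So $\D$ is not nuclear by Lemma \ref{lem:nonnuclear}, and
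\[
\D\subset\wA_\theta\subset\wA_\beta=\A_\beta\quad\text{for every }\beta\in\theta .
\]
If moreover $\D\supset\A_\alpha$, then $C(X_\alpha)\subset C(X_\theta)$. This forces $\theta=\{\alpha\}$, and so $\D=\A_\alpha$.
\end{proof}

\begin{cor}\label{cor:ranktwo}
Suppose that $|\Delta|\geq 2$.
\begin{enumerate}
\item If every $G_i$ has rank one, the intermediate $C^*$-algebras are exactly the $\A_\theta$, $\theta\subset\Delta$.
\item If $\Delta=\{\alpha,\beta\}$, the intermediate $C^*$-algebras are $\A$, $\A_\alpha$, $\A_\beta$, and those between $\Cr$ and $\wA_\Delta\cong C_u^*(\Gamma)\cap L(\Gamma)$. In particular, there are exactly four of them if and only if $\Gamma$ has ITAP.
\end{enumerate}
\end{cor}

\begin{proof}
Combine Corollary \ref{cor:factor}, Proposition \ref{prop:AP} and Lemma \ref{lem:roe}.
\end{proof}

Part (i) is the case treated in \cite{HLB26}. Part (ii) applies to $\mathrm{SL}_3(\mathbb Z)$, for which $\A_\alpha$ and $\A_\beta$ are the crossed products of the projective plane and of its dual.

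\subsection{Maximal $C^*$-subalgebras in rank one}

In this subsection, $G$ is a connected centre-free simple Lie group of real rank one. Then $X$ is a sphere, and $G$ is transitive on ordered pairs of distinct points of $X$. The action of $\Gamma$ on $X$ is minimal. It is topologically free by Lemma \ref{lem:free}'s argument with $X$ in place of $X_\alpha$. Hence $\A$ is simple \cite{AS94}.

We obtain maximal subalgebras by identifying two irreducible representations.

\begin{lem}\label{lem:equalizer}
Let $B$ be a unital $C^*$-algebra, and let $\pi_+,\pi_-:B\to B(H)$ be inequivalent irreducible representations. Suppose that $\delta=\pi_+-\pi_-$ takes values in $\K(H)$. Then $\D=\ker\delta$ is a maximal $C^*$-subalgebra of $B$, and its annihilator is
\begin{equation}\label{eqn:annihilator}
\D^\perp=\{\varrho\circ\delta:\varrho\in B(H)_*\}.
\end{equation}
If $B$ is simple and nuclear, then so is $\D$.
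\end{lem}

\begin{proof}
As the equalizer of two $^*$-homomorphisms, $\D$ is a $C^*$-subalgebra, and it is proper. Write $B^{**}=B(H)\oplus B(H)\oplus M$, where the first two summands correspond to $\pi_+$ and $\pi_-$. Then $\|\varrho\circ\delta\|=2\|\varrho\|$ for all $\varrho\in B(H)_*=\K(H)^*$. So the adjoint of $\delta:B\to\K(H)$ is bounded below. By the closed range theorem, $\delta$ is surjective and \eqref{eqn:annihilator} holds. Therefore
\[
\D^{**}=\D^{\perp\perp}=\{(y,y,m):y\in B(H),\ m\in M\}\cong B(H)\oplus M .
\]
In particular, $\pi_+(\D)$ is irreducible.

If $B$ is nuclear, then $\D^{**}$ is injective, and so $\D$ is nuclear. The normal $^*$-homomorphism $(y,y',m)\mapsto(y,y,m)$ retracts $B^{**}$ onto $\D^{**}$. Hence every representation of $\D$ extends to $B$ on the same Hilbert space. If $B$ is simple, every nonzero representation of $\D$ is therefore faithful, and $\D$ is simple.

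Finally, let $\D\subsetneq C\subset B$ be a $C^*$-algebra. Since $\delta$ is open and $C\supset\ker\delta$, the space $\delta(C)$ is closed. It is nonzero, and it is a $\pi_+(\D)$-bimodule, because
\[
\delta(dcd')=\pi_+(d)\,\delta(c)\,\pi_+(d')\qquad(c\in C,\ d,d'\in\D).
\]
Multiplication by a compact operator turns bounded strong$^*$ convergence into norm convergence. By Kaplansky's density theorem, $\delta(C)$ is thus a $B(H)$-bimodule. So $\delta(C)=\K(H)$, and $C=B$.
\end{proof}

The two representations come from the spherical principal series. That one representation of a group can extend to its boundary crossed product in two ways is familiar from the work of Kuhn and Steger on free groups \cite{KS01}.

Let $m$ be the probability measure on $X$ invariant under a maximal compact subgroup, and put $c(g,x)=\frac{dg_*m}{dm}(x)$. This function is smooth and positive, and $c(gg',x)=c(g,x)\,c(g',g^{-1}x)$. For $t\in\mathbb R$, define a unitary representation of $G$ on $H=L^2(X,m)$ by
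\[
(\sigma_t(g)\xi)(x)=c(g,x)^{\frac12+it}\,\xi(g^{-1}x).
\]
Together with the multiplication operators, $\sigma_t|_\Gamma$ defines a representation $\Pi_t$ of $\A$.

\begin{lem}\label{lem:inequivalent}
The representations $\Pi_t$, $t\in\mathbb R$, are irreducible and pairwise inequivalent.
\end{lem}

\begin{proof}
An intertwiner from $\Pi_t$ to $\Pi_{t'}$ commutes with $C(X)$. So it is multiplication by some $\phi\in L^\infty(X)$. With $r=t-t'$, this function satisfies
\[
\phi(x)\,c(\gamma,x)^{ir}=\phi(\gamma^{-1}x)\qquad(\gamma\in\Gamma).
\]
Put $\Phi(g)=\phi(gP)\,c(g,gP)^{ir}$. The cocycle identity gives, almost everywhere,
\[
\Phi(\gamma g)=\Phi(g)\quad(\gamma\in\Gamma),\qquad \Phi(gq)=\Phi(g)\,c(q,P)^{ir}\quad(q\in P).
\]
The homomorphism $q\mapsto c(q,P)$ maps $P$ onto $(0,\infty)$ and is trivial on the unipotent radical of $P$. That radical acts ergodically on $\Gamma\backslash G$ by Moore's theorem \cite[Section 2.2]{Zim84}. So $\Phi$ is constant. If $r\ne0$, the second identity forces $\Phi=0$. If $r=0$, then $\phi$ is constant.
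\end{proof}

The parameters $t$ and $-t$ are conjugate under the Weyl group, so $\sigma_t$ and $\sigma_{-t}$ are unitarily equivalent representations of $G$ \cite{Kna86}. For $t>0$, fix a unitary $T_t$ with $T_t\sigma_t(g)=\sigma_{-t}(g)T_t$ for all $g\in G$.

\begin{lem}\label{lem:pseudolocal}
For every $f\in C(X)$, the commutator $[T_t,f]$ is compact. It vanishes only when $f$ is constant.
\end{lem}

\begin{proof}
By the intertwining relation, the Schwartz kernel of $T_t$ is a $G$-invariant distributional section of a $G$-equivariant line bundle over $X\times X$. The complement of the diagonal is a single open orbit. There the kernel is therefore a smooth function $k(x,y)$, which vanishes either everywhere or nowhere.

It follows that $f_1T_tf_2$ is compact whenever $f_1,f_2\in C(X)$ have disjoint supports. By Kasparov's lemma \cite[5.4.7]{HR00}, this implies that $[T_t,f]$ is compact for all $f\in C(X)$.

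Suppose that $k=0$. Then $1_YT_t1_{Y'}=0$ for disjoint closed sets $Y,Y'$, and by regularity for disjoint Borel sets. So $T_t$ commutes with $C(X)$ and intertwines $\Pi_t$ with $\Pi_{-t}$, contrary to Lemma \ref{lem:inequivalent}. Hence $k$ vanishes nowhere. If $[T_t,f]=0$, then $k(x,y)(f(y)-f(x))=0$ for $x\ne y$, and $f$ is constant.
\end{proof}

\begin{theo}\label{thm:rankone}
For $t>0$, put
\[
\D_t=\{a\in\A:T_t\Pi_t(a)=\Pi_{-t}(a)T_t\}.
\]
The $\D_t$ are pairwise distinct maximal $C^*$-subalgebras of $\A$ containing $\Cr$. They are simple and nuclear, and $\D_t\cap C(X)=\mathbb C1\neq E(\D_t)$.
\end{theo}

\begin{proof}
Put $\pi_+=\Pi_t$ and $\pi_-=T_t^*\Pi_{-t}(\cdot)T_t$. These representations are irreducible and inequivalent by Lemma \ref{lem:inequivalent}, and they agree on $\Cr$. For $f\in C(X)$ and $\gamma\in\Gamma$, the operator
\[
(\pi_+-\pi_-)(f\lambda_\gamma)=T_t^*\,[T_t,f]\,\sigma_t(\gamma)
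\]
is compact by Lemma \ref{lem:pseudolocal}. So Lemma \ref{lem:equalizer} shows that $\D_t$ is maximal, simple and nuclear.

By \eqref{eqn:annihilator}, $\D_t^\perp$ is a nonzero space of functionals that are normal for $\Pi_t\oplus\Pi_{-t}$. These representations are disjoint for distinct $t>0$, so the $\D_t$ are distinct.

Lemma \ref{lem:pseudolocal} gives $\D_t\cap C(X)=\mathbb C1$. If $E(\D_t)=\mathbb C1$, then $\A_\Delta\subset\D_t\subset\wA_\Delta$. As $\D_t$ is nuclear, this contradicts Lemma \ref{lem:nonnuclear}.
\end{proof}

We close by recording what is left to do.

\begin{rmk}
In higher rank, Corollary \ref{cor:factor} and Proposition \ref{prop:AP} show that every intermediate $C^*$-algebra is a crossed product if and only if $\A_\theta=\wA_\theta$ for each $\theta$ containing two adjacent roots. We have neither proved nor disproved this equality for any such $\theta$.

Apart from the choice of $s_\alpha$, the proof of Proposition \ref{prop:averaging} uses only ergodicity on $G/\Gamma$, the convergence \eqref{eqn:contraction} on an open conull set, and a point with trivial stabilizer. It may therefore be useful for other groups acting on buildings, and for $\Gamma$-invariant operator systems in $\A$.
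\end{rmk}

\end{document}
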